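\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\fp{\mathfrak p}
\DeclareMathOperator{\cupr}{cup}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Solvable rigidity of free and surface groups in Fitting length four}
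\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A free group is determined neither by its nilpotent quotients nor by its solvable quotients of bounded derived length. We show that, among finitely generated residually nilpotent groups, it is determined by its finite solvable quotients of Fitting length at most four. The same holds for closed orientable surface groups. It follows that all these groups have trivial solvable genus. The certificate we construct is a solvable representation at which a Fox Jacobian drops rank.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group is \emph{parafree} if it is residually nilpotent and has the same nilpotent quotients as a free group. Baumslag \cite{Ba67} found parafree groups which are not free, and which even have the same metabelian quotients as a free group.

One can ask whether solvable quotients in general do better. The \emph{solvable genus} of a group $\Gamma$ consists of the finitely generated, residually (finite solvable) groups with the same finite solvable quotients as $\Gamma$. Throughout, $\Gamma$ is a finitely generated free group or the fundamental group of a closed orientable surface of genus at least two. The main general result is

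\begin{theorem}[Jaikin-Zapirain \cite{JZ23}]\label{Thm:JZ}
Every group in the solvable genus of $\Gamma$ is residually-$p$ for every prime $p$.
\end{theorem}

This leaves the following open.

\begin{question}\label{Q}
Is $\Gamma$ the only group in its solvable genus? If so, how complicated are the solvable quotients needed to recognize it?
\end{question}

This is the solvable counterpart of Remeslennikov's question about all finite quotients. It asks for more, since symmetric and linear groups are no longer available as quotients. Jaikin-Zapirain and Morales \cite{JZM} answered the first part for surface groups among groups of cohomological dimension two with vanishing second $\ell^2$-Betti number. Wilton \cite{Wi} and Morales \cite{Mo} proved rigidity within classes of groups admitting hierarchies, using all finite quotients.

Our starting point is Nichols's study of sutured handlebodies \cite{Ni}. There a topological property is certified by the rank of a Fox Jacobian in a one-dimensional, or more generally solvable, representation. Maximal rank is a Zariski open condition, and a representation of small derived length kills the Fox derivatives of deep commutators. We apply this kind of test to the Jacobian of a presentation, where it is a \emph{drop} in rank that certifies that the group is not free. Nichols's obstruction shows that no bound on derived length is possible (Example~\ref{ex:derived}). The task is to find, nevertheless, a point of the Zariski closed locus where the rank drops.

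\subsection{Statement of Results}

We answer the first part of Question~\ref{Q} with no hypothesis on presentations, dimension or splittings.

\begin{theorem}\label{Thm:genus}
Every group in the solvable genus of $\Gamma$ is isomorphic to $\Gamma$.
\end{theorem}

For the second part there is a uniform bound. A group has \emph{Fitting length} at most $n$ if it has a normal series with $n$ nilpotent factors.

\begin{theorem}\label{Thm:fitting}
Let $G$ be finitely generated and residually nilpotent. If $G$ and $\Gamma$ have the same finite quotients of Fitting length at most four, then $G\cong\Gamma$.
\end{theorem}

Baumslag's examples show that four cannot be replaced by one. We do not know whether two or three suffice. Since free solvable groups are residually nilpotent, we deduce that parafree groups have no analogue for the derived series.

\begin{corollary}
Let $G$ be finitely generated and residually solvable, and let $F$ be free. If $G/G^{(n)}\cong F/F^{(n)}$ for all $n$, then $G\cong F$.
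\end{corollary}

Both theorems come from a criterion for residually finite rationally solvable (RFRS) groups.

\begin{definition}
A group $G$ is \emph{admissible} if it is finitely generated, bi-orderable, and has a chain $G=G_0\ge G_1\ge\cdots$ of normal subgroups of $2$-power index with $\bigcap G_i=1$ and $G_{i+1}\supseteq\ker(G_i\to H_1(G_i;\mathbb Q))$. A subgroup $U\le G$ is \emph{shallow} if it has finite index and contains $V^{(2)}$ for some normal subgroup $V$ of $2$-power index. We write $\cupr(U)$ for the dimension of the subspace of $H^2(U;\F_2)$ spanned by products of degree one classes.
\end{definition}

\begin{theorem}\label{Thm:cup}
If $G$ is admissible and $\cupr(U)\le1$ for every shallow $U\le G$, then $G$ is free or a closed surface group.
\end{theorem}

Section~\ref{s:defs} collects background. In Section~\ref{s:pair} we evaluate cup products on a generic $2$-cycle, and use Kielak's theorem \cite{Ki} to choose a map from a finite-index subgroup onto $\Z$. Section~\ref{s:ker} shows that its kernel is free, in the spirit of \cite{KL,Fi,FLS}. Section~\ref{s:nondeg} shows that the pairing is nondegenerate; the argument is modelled on Lov\'asz's treatment of the Dilworth truncation \cite{Lo}. In Section~\ref{s:1d} we deduce that the deck transformation acts birationally on a variety of characters and twisted cycles. A periodic point of this map is the certificate. The use of periodic points over finite fields to build finite quotients is due to Borisov and Sapir \cite{BS}. Section~\ref{s:solv} proves the theorems above.

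\section{Basic definitions and facts}\label{s:defs}

We fix $k=\overline{\F}_2$. All subalgebras contain $1$. Admissible groups are torsion-free and residually-$2$, and their finitely generated subgroups are admissible. The intersection of two shallow subgroups is shallow. So is a shallow subgroup of a normal subgroup of $2$-power index.

\subsection{Torsion in Alexander modules}

Let $U=K\rtimes\langle\tau\rangle$ be finitely generated. Then $H_1(K;\F_2)$ is a finitely generated $\F_2[\tau^{\pm1}]$-module. Its torsion records the values of $\tau$ at which the Fox Jacobian drops rank.

\begin{lemma}\label{Lem:cert}
Suppose $G$ is finitely generated and $\cupr(U)\le1$ for every shallow $U$. Let $N$ be the kernel of a map of $G$ onto $\Z$. Then for shallow $U$, the torsion submodule $T$ of $H_1(U\cap N;\F_2)$ has dimension at most one.
\end{lemma}

\begin{proof}
Write $U=K\rtimes\langle\tau\rangle$ with $K=U\cap N$. Replacing $\tau$ by a power keeps $U$ shallow, so assume $\tau$ acts trivially on the finite set $T$. Since $T$ is a direct summand, every functional on $T$ extends to a class $b\in H^1(U;\F_2)$. Let $\varphi$ be the class dual to $\tau$. By the Wang sequence, each $z\in T$ comes from a class in $H_2(U;\F_2)$, on which $\varphi\cup b$ takes the value $b(z)$. Hence $\cupr(U)\ge\dim T$.
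\end{proof}

\subsection{Almost invariant functions}

Let $H$ be an infinite group and $L\supseteq k$ a field. A function $f:H\to L$ is \emph{almost invariant} if, for each $h\in H$, we have $f(xh)=f(x)$ for all but finitely many $x$. Modulo finitely supported functions these form an algebra $\cE(H;L)$, on which $H$ acts by left translation, and
\[
\cE(H;L)/L=H^1(H;LH).
\]
We say $f$ is \emph{trivial on} an infinite subgroup $K$ if it has a representative constant on every coset $xK$. Equivalently, its class restricts to zero in $H^1(K;LH)$.

We use the theorem of Bergman, Bowditch and Dunwoody \cite{Bo02,Di}: \emph{if $H$ is finitely generated, every $H$-invariant Boolean algebra of almost invariant subsets of $H$ has a nested $H$-invariant generating set.}

\begin{lemma}\label{Lem:tree}
Let $H\ne1$ be finitely generated and torsion-free, and let $R\subseteq\cE(H;k)$ be an invariant subalgebra. Then $H=H_1*\cdots*H_m*F$, with $m\ge0$, $H_i\ne1$ and $F$ free, where $R$ consists of the functions trivial on every $H_i$. A nontrivial subgroup on which all of $R$ is trivial is conjugate into some $H_i$.
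\end{lemma}

\begin{proof}
Elements of $R$ take finitely many values, so $R$ is spanned by indicator functions. Suppose first that finitely many orbits of a nested generating set generate $R$. They are the half-trees of an $H$-tree with trivial edge stabilizers and a base vertex $v$ \cite[Chapter II]{DD}. This gives the decomposition. By Mayer--Vietoris, the functions trivial on the vertex groups are spanned by the half-trees and $1$. They form an algebra, which is therefore $R$. If $R$ is trivial on $K$, then the cocycle sending $g$ to the edge path $[v,gv]$ is inner on $K$. So $K$ has a bounded orbit and fixes a vertex.

In general $R$ is an increasing union of such algebras. The associated systems of free factors decrease, by the last assertion, so they stabilize by the theorems of Kurosh and Grushko.
\end{proof}

\subsection{Division rings and Novikov rings}

Let a bi-orderable group $G$ act on $L$ by $k$-automorphisms. Let $D(G)$ be the division closure of the skew group ring $L*G$ in the Malcev--Neumann series. We write $D_k(G)\subseteq D(G)$ for the division closure of $kG$. Automorphisms of $L$ commuting with $G$ extend to $D(G)$. By Hughes's uniqueness theorem \cite{Hu}, so does the involution $(cg)^*=g^{-1}c$. If $H$ is normal of finite index, a transversal is a basis of $D(G)$ over $D(H)$. Right multiplication then represents elements of $D(G)$ by matrices over $D(H)$.

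If $G=N\rtimes\langle t\rangle$, the \emph{Novikov rings} are $\Lambda_+=(L*N)((t))$ and $\Lambda_-=(L*N)((t^{-1}))$. Both $\Lambda_+$ and $D(G)$ lie in $D(N)((t))$. We write $\Lambda^k_\pm$ for the Novikov rings of $kG$.

\begin{theorem}[Kielak \cite{Ki}, Jaikin-Zapirain {\cite[Appendix]{JZ21}}; see also \cite{OS}]\label{Thm:kielak}
Let $G\ne1$ be admissible and $\Sigma\subset D(G)$ finite. There are a term $G_i$ of the chain and a map of $G_i$ onto $\Z$ such that the matrices over $D(G_i)$ representing $\Sigma$ have all entries in $\Lambda_+$.
\end{theorem}

In \cite{JZ21} this is proved for ordinary group rings $E[G]$ over a division ring $E$. Our version follows by taking $E=D(G)$. The homomorphism $L*G\to E[G]$ sending $cg$ to $g$ with coefficient $cg\in E$ extends to Malcev--Neumann series and preserves supports. An element of $D(N)$ lies in $L*N$ exactly when its support is finite. For the same reason, $D_k(G_i)\cap\Lambda_+\subseteq\Lambda_+^k$.

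\subsection{Periodic points}

\begin{theorem}[Hrushovski \cite{Hr}, Varshavsky \cite{Va}]\label{Thm:periodic}
Let $f$ be a birational self-map of an irreducible variety over $k$, defined on a dense open set $Z$. Then $f$ has a periodic point whose orbit lies in $Z$.
\end{theorem}

Indeed, if all the data are defined over $\F_q$, these references provide $z\in Z$ whose image under $f$ is its image under a power of the $q$-Frobenius.

\section{A generic pairing}\label{s:pair}

\emph{In Sections~\ref{s:pair}--\ref{s:1d}, $G$ is one-ended and satisfies the hypotheses of Theorem~\ref{Thm:cup}.}

\subsection{Choosing a map to $\Z$}

Fix generators of $G$, and finitely many relators whose Fox gradients span the same $D_k(G)$-space as the gradients of all relators. Let $X$ be an ordered triangulation of the resulting presentation complex, and $\widehat X$ its cover with deck group $G$. The finitely supported $k$-cochains $C^i$ on $\widehat X$ are finitely generated free $kG$-modules. Put $M_0=C^2/\delta C^1$, and let $d$ be the rank of $C^1$.

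Let $L$ be the fraction field of $\Sym_k(M_0^{d+1})$, with its $G$-action. The $d+1$ inclusions of $M_0$ extend to $L$-linear equivariant maps
\[
\ell_0,\dots,\ell_d:L\otimes_k M_0\to L.
\]
We think of these as independent generic $2$-cycles. For $a,b\in L\otimes_k C^1$, set
\[
J_i(a,b)=\sum_{g\in G}\ell_i(a\cup gb)\,g\ \in L*G.
\]
One checks on monomials that $J_i(xa,yb)=xJ_i(a,b)y^*$. So $J_i$ extends over $D(G)$. By the Leibniz rule it descends to $H^1(D(G)\otimes_{kG}C^*)$, a space of dimension $s\le d$. Let $\cK_i$ be its left kernel, and let $W=\cK_1+\dots+\cK_d$.

Permutations of the $\ell_i$ define automorphisms of $L$, so the dimension of a sum of $j$ of the kernels depends only on $j$. It cannot increase $d+1$ times. Hence $\cK_0\subseteq W$. Choose bases $a_1,\dots,a_s$ and $b_1,\dots,b_s$, and $\kappa\le w\le s$, such that
\begin{equation}\label{eq:gram}
W=\langle a_1,\dots,a_w\rangle,\qquad J_0(a_i,b_j)=\begin{cases}1&i=j>\kappa,\\0&\text{otherwise.}\end{cases}
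\end{equation}

Choose changes of basis which bring the coboundary maps (over $D_k(G)$) and each $J_i$ to diagonal form with entries $0$ and $1$. Let $\Sigma$ contain the entries of these matrices, of the matrices giving the bases $a_j$ and $b_j$, and of their inverses. Let it also contain coefficients expressing $a_1,\dots,a_w$ in terms of bases of $\cK_1,\dots,\cK_d$, and conversely. Close $\Sigma$ under $*$ and apply Theorem~\ref{Thm:kielak}.

We replace $G$ by the resulting subgroup, $X$ by its cover, and each basis by its translates under a transversal. The objects $\widehat X$, $L$ and $\ell_i$ do not change, and \eqref{eq:gram} persists after reindexing. Now $G=N\rtimes\langle t\rangle$, and all our matrices lie over a $*$-invariant subring of $D(G)\cap\Lambda_+$. Conjugating by $*$ maps this subring to $\Lambda_-$ too. Therefore:

\begin{itemize}
\item The $a_j$ are a basis of $H^1(X;\Lambda_+)$, the $b_j$ are a basis of $H^1(X;\Lambda_-)$, and \eqref{eq:gram} holds. Here $\cK_i$ and $W$ now denote the kernels in $H^1(X;\Lambda_+)$ and their sum. Each $J_i$ is diagonal with entries $0,1$ in suitable bases.
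\item The Fox gradient of every relator is a $\Lambda^k_\pm$-combination of those of $X$. So $H^1(X;\Lambda_\pm)=H^1(G;\Lambda_\pm)$, and $I_G\otimes_{kG}\Lambda^k_\pm$ is projective, where $I_G$ is the augmentation ideal.
\end{itemize}

\subsection{Cohomology classes as functions}

Write $G=\langle t,Y\rangle$ with $Y\subset N-\{1\}$ finite. Since $G$ is one-ended, $Y$ is nonempty. For an interval $I\subseteq\Z$, let $N_I$ be generated by the sets $t^iYt^{-i}$ with $i\in I$. Let $\cA=\cE(N;L)$. Let $\cP_n$ and $\cQ_n$ be the algebras of almost invariant functions constant on the left cosets of $N_{\le n}$ and $N_{\ge n}$, respectively. They embed in $\cA$. Put
\[
\cP=\bigcup\cP_n,\qquad\cQ=\bigcup\cQ_n.
\]
Note that $\cP_n$ decreases and $\cQ_n$ increases with $n$. A subscript $k$ denotes $k$-valued functions. The group $G$ acts on $\cA$ through its actions on $N=G/\langle t\rangle$ and on $L$.

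Regard $\Lambda_\pm$ and $\Lambda=\prod_{i\in\Z}(L*N)t^i$ as spaces of functions on $G$, with $G$ acting by right translation. A cocycle with these coefficients is the coboundary of a function $G\to L$, unique up to a constant. Since $t-1$ acts bijectively on $\Lambda_\pm$ and surjectively on $\Lambda$, we may normalize this function to be constant on cosets of $\langle t\rangle$. This gives
\[
H^1(G;\Lambda_+)=\cP/L,\qquad H^1(G;\Lambda_-)=\cQ/L,\qquad H^1(G;\Lambda)=\cA/L.
\]
We identify $\cK_i$ and $W$ with their preimages in $\cP$.

The coordinates of a class in a given basis, and the values on $Y$ of its normalized cocycle, determine each other by fixed matrices over $\Lambda_\pm$. So, up to a bounded change in $n$, membership in $\cP_n$ means that all coordinates involve only degrees $\ge n$. Likewise membership in $\cQ_n$ means degrees $\le n$. We use this freely.

Consider the sequence $0\to L*G\to\Lambda_+\oplus\Lambda_-\to\Lambda\to0$, and its analogue over $k$. As $G$ is one-ended, the long exact sequences give
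\begin{equation}\label{eq:M}
\cP\cap\cQ=L,\qquad M:=\cA_k/(\cP_k+\cQ_k)\ \subseteq\ H^2(G;kG).
\end{equation}
The same sequences on $X$ embed $M$ in $M_0$ and $\cA/(\cP+\cQ)$ in $L\otimes M_0$. Thus every $L$-linear $\ell:L\otimes M_0\to L$ is a functional on $\cA$, and the common kernel of all of them is $\cP+\cQ$.

Let $\alpha\in\cP$ and $\beta\in\cQ$, and represent them by functions on the vertices of $\widehat X$. The formula $\delta(\alpha\beta)=\delta\alpha\cup\beta+\alpha\cup\delta\beta$ shows that $\alpha\beta$ maps to the class of $\delta\alpha\cup\delta\beta$. So $\ell_i(\alpha\beta)$ is the coefficient of $1$ in $J_i(\alpha,\beta)$. We write $\perp$ for annihilators under the pairing $\ell_0(\alpha\beta)$ between $\cP$ and $\cQ$.

\subsection{Tame functionals}

An $L$-linear map $\xi:\cP\to L$ is \emph{tame} if it kills some $\cP_n$ and, for each $\alpha$, we have $\xi(x\alpha)=0$ for all but finitely many $x\in N$. Examples are $\alpha\mapsto\alpha(x)-\alpha(y)$ and, by considering supports, $\alpha\mapsto\ell(\alpha\beta)$ for any $\ell$ and any $\beta\in\cQ$. By a \emph{function of} $\alpha_1,\dots,\alpha_j\in\cP_n$ we mean $h(\alpha_1,\dots,\alpha_j)$ for an arbitrary map $h:L^j\to L$. It again lies in $\cP_n$.

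\begin{lemma}\label{Lem:tame}
Let $\xi$ be tame.
\begin{enumerate}
\item If $\xi$ kills $\cQ^\perp=\cK_0$, then $\xi(\alpha)=\ell_0(\alpha\beta)$ for some $\beta\in\cQ$.
\item On each $\cP_n$, $\xi$ is a finite linear combination of point evaluations.
\item If $\xi$ kills a subalgebra, it kills every function of elements of that subalgebra.
\end{enumerate}
The same holds with $\cP$ and $\cQ$ exchanged.
\end{lemma}

\begin{proof}
Modulo any $\cP_n$, the elements $ga_j$ span $\cP$ over $L$. Tameness says that $\mu_j=\sum_g\xi(ga_j)g$ lies in $\Lambda_-$. For (1), take $\beta=\sum_{j>\kappa}\mu_jb_j$. On $\cP_n$, the value of $\xi$ involves finitely many coefficients of the coordinates, and each of these involves finitely many values of the function. This gives (2), and (3) follows by polynomial interpolation.
\end{proof}

\section{The structure of the kernel}\label{s:ker}

\begin{lemma}\label{Lem:control}
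There is $r>0$ with the following properties.
\begin{enumerate}
\item If $j-i\ge r$, every $f\in\cA$ trivial on $N_{[i,j]}$ lies in $\cP_j+\cQ_i$. In particular $\cP_j\cQ_i\subseteq\cP_j+\cQ_i$.
\item Let $n\ge0$. If $g\in N$ is killed by every cocycle $N\to kN$ vanishing on $N_{[-n,n]}$, then $g\in N_{[-n-r,n+r]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right $kG$-module $I=I_G/(t-1)kG$ is a quotient of $kG^Y$, and is isomorphic to $I_N$ over $kN$. Since $t-1$ is invertible in $\Lambda_\pm^k$, the modules $I\otimes\Lambda^k_\pm$ are projective. So there are a finite matrix $\Phi$, whose columns are relations of $I$, and matrices $\Psi_\pm$ over $\Lambda^k_\pm$, such that $1-\Phi\Psi_\pm$ kills every relation. Choose $r$ larger than twice the absolute value of each degree in $\Phi$, and such that $\Phi\Psi_-$ has degrees $\le r$ and $\Phi\Psi_+$ has degrees $\ge-r$.

For (1), the cocycle of $f$ can be taken to have no terms in degrees $i,\dots,j$. Its upper and lower parts then each kill the columns of $\Phi$. So each kills all relations and is a cocycle.

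For (2), lift $g-1$ to $v\in kG^Y$. The coefficient of $t^i$ in $(1-\Phi\Psi_-)v$ is a cocycle as a function of $g$. For $i>n+r$ it vanishes on $N_{[-n,n]}$. So $(1-\Phi\Psi_-)v$ has degrees $\le n+r$. Let $v_1$ be the part of $\Psi_-v$ in degrees $>n$, a finite sum. Then $v-\Phi v_1$ is a lift of $g-1$ with degrees $\le n+r$. Repeating with $\Psi_+$ gives a lift with degrees in $[-n-r,n+r]$. Thus $g-1\in I_HkN$ for $H=N_{[-n-r,n+r]}$, which means $g\in H$.
\end{proof}

\begin{proposition}
The group $N$ is free.
\end{proposition}

\begin{proof}
Fix $n$. For finitely generated $H$ with $N_{[-n-r,n+r]}\le H\le N$, let $H^\sharp$ be the smallest free factor of $H$ containing $N_{[-n,n]}$. By Lemma~\ref{Lem:tree}, only the constants in $\cE(H^\sharp;k)$ are trivial on $N_{[-n,n]}$. So a cocycle $N\to kN$ vanishing on $N_{[-n,n]}$ is inner on $H^\sharp$. Being zero on an infinite subgroup, it is zero on $H^\sharp$. Lemma~\ref{Lem:control} gives $H^\sharp\le N_{[-n-r,n+r]}$.

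As $H$ grows, $H^\sharp$ therefore increases among the free factors of $N_{[-n-r,n+r]}$, and so stabilizes. The limit is a free factor of every finitely generated subgroup of $N$ containing it. Letting $n$ grow, we see that $N$ is a free product of finitely generated groups.

If $N$ is not free, then by Stallings's theorem it has a finitely generated one-ended free factor $K$. Embed $I\otimes\Lambda_+^k$ as a summand of $(\Lambda_+^k)^Y$. The coefficients of the resulting cocycle $N\to(\Lambda^k_+)^Y$ are inner on $K$, so their augmentations vanish on $K$. Hence the subspace $H_1(K;k)$ of $H_1(N;k)=I\otimes k[t^{\pm1}]$ dies in $I\otimes k((t))$. That is, it consists of torsion. But $K$ is residually-$2$ and not cyclic, so $\dim H_1(K;k)\ge2$. This contradicts Lemma~\ref{Lem:cert}.
\end{proof}

\begin{proposition}\label{Prop:open}
Let $R\subseteq\cA_k$ be an $N$-invariant subalgebra containing $(\cP_n)_k+(\cQ_{-n})_k$ for some $n$. Then $N$ has a finitely generated free factor $H_1*\dots*H_m$, with $H_i\ne1$, such that $R$ consists of the functions trivial on all $H_i$. Restriction to cosets gives
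\[
\cA_k/R=\bigoplus_{x\in\cC}E_x,\qquad\cC=\coprod_i N/H_i,\qquad E_{gH_i}=g\cdot H^1(H_i;kH_i).
\]
The algebra $R$ acts on $E_x$ through a homomorphism $\epsilon_x:R\to k$, and the $\epsilon_x$ are distinct.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:control}, $R$ contains all functions trivial on some finitely generated free factor $H$. Half-trees of a Bass--Serre tree show that these functions separate the cosets of $H$. Let $R_H$ be the image of $R$ in $\cE(H;k)$. An element of $R$ is nonconstant on only finitely many cosets of $H$, and multiplying by a separating function isolates any one of them. So $R$ consists of all functions whose restriction to each coset $gH$ lies in $gR_H$. Now apply Lemma~\ref{Lem:tree} to $R_H$. Restriction is onto because cocycles extend from free factors. Finally, $\epsilon_x(f)$ is the value of $f$ at almost all points of $x$, and half-trees separate distinct cosets.
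\end{proof}

\begin{remark}\label{Rem:fields}
Call a subalgebra of $\cP$ or $\cQ$ \emph{saturated} if it contains all functions of its elements. The $\cP_n$ and $\cQ_n$ are saturated. By Lemma~\ref{Lem:tame}, so is any algebra which is an annihilator. A saturated subalgebra of $\cP$ is spanned by indicator functions modulo any $\cP_n$, and similarly in $\cQ$. Likewise $\cA$ is spanned by indicator functions modulo $\cP_n+\cQ_{-n}$, by Lemma~\ref{Lem:control}. Applying $k$-linear maps $L\to k$ to values, we get
\[
\cA/(P+Q)=L\otimes_k\bigl(\cA_k/(P_k+Q_k)\bigr)
\]
whenever $P\supseteq\cP_n$ and $Q\supseteq\cQ_{-n}$ are saturated.
\end{remark}

\section{Nondegeneracy of the pairing}\label{s:nondeg}

The next lemma uses the genericity of $\ell_0$ to turn kernels into algebras. We will apply it twice.

\begin{lemma}\label{Lem:ring}
Let $Q'=\cQ$, or else suppose $\kappa=0$ and let $Q'=\cQ_0$. Let $B$ be the algebra generated by $\cK=(Q')^\perp$, and put $Q=B^\perp$ and $P=Q^\perp$. Then $P$, $Q$ and $P+Q$ are $N$-invariant algebras.
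\end{lemma}

\begin{proof}
Invariance is clear. Every tame functional on $\cQ$ killing $Q'$ is represented by an element of $\cK$. This is trivial in the first case, and is Lemma~\ref{Lem:tame} in the second. Since $Q'$ is cut out by tame functionals, $Q\subseteq\cK^\perp=Q'$.

Let $\alpha\in\cK$, and let $\ell:L\otimes M_0\to L$ be $L$-linear. There is a $k$-derivation $\partial$ of $L$ with $\partial\circ\ell_0=\ell$ on $M_0$. Apply it to the values of functions; it preserves $Q'$. Differentiating $\ell_0(\alpha\beta)=0$ for $\beta\in Q'$ shows that the tame functional $\beta\mapsto\ell(\alpha\beta)+\ell_0((\partial\alpha)\beta)$ kills $Q'$. So for some $\alpha'\in\cK$,
\[
\ell(\alpha\beta)=\ell_0\bigl((\alpha'-\partial\alpha)\beta\bigr)\qquad\text{for all }\beta\in\cQ.
\]
Since $\partial\alpha$ is a function of $\alpha$, the right side vanishes for $\beta\in Q$. As $\ell$ was arbitrary, for $\beta\in Q$ we can write $\alpha\beta=\alpha_1+\beta_1$ with $\alpha_1\in\cP$ and $\beta_1\in\cQ$. Then
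\[
\ell_0(B\beta_1)=\ell_0(B\alpha\beta)=0,\qquad\ell_0(\alpha_1Q')=\ell_0(\alpha\beta Q')=0.
\]
Thus $\cK Q\subseteq\cK+Q$, and by induction $BQ\subseteq B+Q$. It follows that $\ell_0(BQQ)=0$, so $Q$ is an algebra.

For $\beta\in Q$ and any $\ell$, the tame functional $\alpha\mapsto\ell(\alpha\beta)$ kills $B\supseteq\cK_0$. It is therefore represented by an element of $Q$, and so kills $P$. Hence for $\alpha\in P$ we can again write $\alpha\beta=\alpha_1+\beta_1$. Now $\ell_0(\alpha_1Q)=\ell_0(\alpha\beta Q)=0$, and $\ell_0(B\beta_1)=\ell_0(\alpha B\beta)=0$ because $B\beta\subseteq B+Q$. So $PQ\subseteq P+Q$. Finally, this gives $\ell_0(PPQ)=0$, so $P$ is an algebra.
\end{proof}

\begin{lemma}\label{Lem:W}
If $Q'=\cQ$, then $P=W$ and $Q=W^\perp$.
\end{lemma}

\begin{proof}
The automorphism of $L$ exchanging $\ell_0$ and $\ell_i$ exchanges $\cK_0$ and $\cK_i$. So each element of $\cK_i$ is a function of an element of $\cK_0$, and $W\subseteq P$. Since $W^{\perp\perp}=W$ by \eqref{eq:gram}, it remains to show $B\subseteq W$.

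Let $L'\subseteq L$ be the field generated over $k$ by $\ell_1(M_0),\dots,\ell_d(M_0)$. The spaces $\cK_1,\dots,\cK_d$ are defined over $L'$. Applying $L'$-linear maps $L\to L'$ to coefficients, we see that $W$ is cut out by tame functionals with coefficients in $L'$. Let $\xi$ be one of these. It kills $\cK_0$, so $\xi(\alpha)=\ell_0(\alpha\beta)$ for some $\beta\in\cQ$.

Fix $\alpha_0\in\cK_0$. The functional $f\mapsto\ell_0(\alpha_0f)$ kills $\cP+\cQ$, so it extends to some $\ell:L\otimes M_0\to L$. Let $z$ be an indeterminate. There is an $L'$-embedding $\sigma:L\to L(z)$ with $\sigma\circ\ell_0=\ell_0+z\ell$ on $M_0$; algebraic independence is seen at $z=0$. For $k$-valued $\alpha\in\cP$,
\[
\xi(\alpha)=\sigma(\xi(\alpha))=\ell_0\bigl((1+z\alpha_0)\,\alpha\cdot\sigma\beta\bigr).
\]
By Lemma~\ref{Lem:tame}(2), the outer terms then agree for $L(z)$-valued $\alpha$ as well. Taking $\alpha=(1+z\alpha_0)^{-1}$ gives $\xi(\alpha)=\ell_0(\sigma\beta)=0$. Expanding in $z$, we find that $\xi$ kills every power of $\alpha_0$. On a given finite set, a polynomial in $\alpha_1,\dots,\alpha_j\in\cK_0$ agrees with a polynomial in a general linear combination $\alpha_0$ of them. So $\xi$ kills $B$.
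\end{proof}

\begin{proposition}\label{Prop:nondeg}
We have $\kappa=0$. In particular $M\ne0$.
\end{proposition}

\begin{proof}
Take $P$ and $Q$ as in Lemma~\ref{Lem:W}. Modulo constants they have bases $\{a_j:j\le w\}$ and $\{b_j:j\le\kappa\text{ or }j>w\}$, with $s+\kappa$ elements in all. We claim there is $c>0$ such that, for all $n$,
\begin{equation}\label{eq:local}
\cP_nP\subseteq P+\cP_{n-c},\qquad(P\cap\cP_{n+c})\,\cQ_n\subseteq P+\cQ_n.
\end{equation}
For the first inclusion, let $\alpha\in\cK_i$ and $\alpha'\in\cP_n$. Since $\alpha'\cQ_{n-r}\subseteq\cP+\cQ$, we have $\ell_i(\alpha\alpha'\cQ_{n-r})=0$. In bases diagonalizing $J_i$, this shows $\alpha\alpha'\in\cK_i+\cP_{n-c}$. For the second, an element of $P\cap\cP_{n+c}$ is a sum of elements $\alpha\in\cK_i\cap\cP_{n+r}$, if $c$ is large. For $\beta\in\cQ_n$, write $\alpha\beta=\alpha_1+\beta_1$ with $\alpha_1\in\cP$ and $\beta_1\in\cQ_n$. Then $\ell_i(\alpha_1\cQ)=\ell_i(\alpha\beta\cQ)=0$, so $\alpha_1\in\cK_i$.

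For large $n$, let $R_n$ be the $k$-algebra generated by the $k$-valued elements of the four algebras
\[
\cP_n,\qquad P\cap\cP_{-n+c},\qquad\cQ_{-n},\qquad Q\cap\cQ_{n-c-r}.
\]
It is spanned by products $\alpha'\alpha\beta'\beta$ with one factor from each, in this order. By \eqref{eq:local}, $\alpha\beta'=\alpha_1+\beta_1$ with $\alpha_1\in P$ and $\beta_1\in\cQ_{-n}$, and $\alpha'\alpha_1\in P+\cP_{n-c}$. Lemmas~\ref{Lem:control} and~\ref{Lem:ring} put both $\alpha'\alpha_1\beta$ and $\alpha'\beta_1\beta$ in $\cP+\cQ$. Thus $R_n\subseteq\cP+\cQ$.

Put $R_n^0=(\cP_n)_k+(\cQ_{-n})_k$. For a $kN$-module $E$, let $\rk E$ be the dimension of $D(N)\otimes_{kN}E$. By Proposition~\ref{Prop:open}, $\cA_k/R_n$ is a direct sum of cokernels of nonzero maps $kN\to kN^j$, one for each free group $H_i$. Such maps stay injective over $D(N)$. So $\operatorname{Tor}_1^{kN}(D(N),\cA_k/R_n)=0$, and
\begin{equation}\label{eq:rank}
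\rk(R_n/R_n^0)\le\rk(\cA_k/R_n^0).
\end{equation}

We estimate both sides using Remark~\ref{Rem:fields}. Let $C$ denote a large constant independent of $n$. By Lemma~\ref{Lem:control}, $\cA/(\cP_r+\cQ_{-r})$ is a quotient of $H^1(H;LN)$ for a finitely generated free factor $H$, so it is finitely generated over $L*N$. Fixed generators for it, together with all $t^ia_j$ and $t^ib_j$ for which $-C\le i\le n+C$ and $-n-C\le i\le C$ respectively, generate $\cA/(\cP_n+\cQ_{-n})$. So the right side of \eqref{eq:rank} is at most $2ns+O(1)$.

Since $\cP\cap\cQ=L$, an element of $R_n$ has well-defined coordinates with respect to the $a_j$ and $b_j$. Keep the $s+\kappa$ coordinates belonging to $P$ and $Q$, in degrees $|i|\le n-C$. This maps $L\otimes(R_n/R^0_n)$ onto a free $L*N$-module of rank $2n(s+\kappa)-O(1)$. Letting $n\to\infty$ in \eqref{eq:rank} gives $\kappa=0$.

If $M=0$, then $J_0=0$, so $s=0$ and $M=H^1(N;kN)$. This group is nonzero because $N$ is free and nontrivial.
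\end{proof}

\section{Finding one-dimensional representations}\label{s:1d}

Now apply Lemma~\ref{Lem:ring} with $Q'=\cQ_0$. Since $\kappa=0$, we have $\cP_r\subseteq\cK\subseteq\cP_{-c}$ for some $c$. So $P\supseteq\cP_r$ and $Q\supseteq\cQ_{-c-r}$. Also $P$ and $Q$ are each other's annihilators, so they are contained in some $\cP_{-n}$ and $\cQ_n$. Apply Proposition~\ref{Prop:open} to $R=P_k+Q_k$. We obtain groups $H_i$ and a surjection
\[
\bigoplus_{x\in\cC}E_x\longrightarrow M.
\]
Let $L_0\subseteq L$ be the field generated over $k$ by the ratios $\ell_0(u)/\ell_0(v)$, for $u,v\in M$ and $v\ne0$. It is $G$-invariant. The next proposition says that the projectivized dual of $M$ is birational to the product of the projectivized duals of the $E_x$.

\begin{proposition}\label{Prop:birational}\leavevmode
\begin{enumerate}
\item No nonzero element of $\Sym_k(\bigoplus E_x)$ which is homogeneous in each $E_x$ vanishes at $\ell_0$.
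\item The field $L_0$ is generated by the ratios $\ell_0(u)/\ell_0(v)$ with $u,v$ in a common $E_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $f\in\cA$, write $f_x\in L\otimes E_x$ for its components. For $\rho\in P+Q$ we have
\begin{equation}\label{eq:ev}
\ell_0(\rho f)=\sum_x\epsilon_x(\rho)\,\ell_0(f_x).
\end{equation}

(1) Take finitely many $x$ and finite-dimensional subspaces $E'_x\subseteq E_x$. Consider the morphism
\[
\bigl((\lambda_x),\ell\bigr)\longmapsto\bigl(\lambda_x\ell|_{E'_x}\bigr)\in\prod(E'_x)^*,
\]
where the $\lambda_x$ are scalars and $\ell$ is a functional on the image of $\bigoplus E'_x$ in $M$. As $\ell_0$ is generic, a multihomogeneous polynomial vanishing at $\ell_0$ vanishes on the image of this morphism. So it suffices to show that the differential at $((1),\ell_0)$ is onto.

An element of $\bigoplus L\otimes E'_x$ annihilating the image of the differential is represented by some $f=\alpha+\beta\in\cP+\cQ$ with all $\ell_0(f_x)=0$. By \eqref{eq:ev}, $\beta\in P^\perp=Q$ and $\alpha\in Q^\perp=P$. So the element is zero.

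(2) We first observe that $\cP/P$ is a free $L*N$-module. Let $\mathcal L\supseteq P$ consist of the elements whose coordinates have degrees $\ge-n$, with $n$ large. Then $\cP/\mathcal L$ is free and $\mathcal L/P$ is finitely generated. A tame functional $\xi$ is the coefficient of $1$ in the $L*N$-linear map
\[
\alpha\longmapsto\sum_{g\in N}g\bigl(\xi(g^{-1}\alpha)\bigr)\,g.
\]
Since $P=Q^\perp$, such maps to $L*N$ separate the points of $\mathcal L/P$. As $N$ is free, left ideals of $L*N$ are free \cite{Co}. So we can split off free summands of $\mathcal L/P$ until nothing remains; the number of steps is bounded by the number of generators. This proves the observation. Consequently tame functionals on $P$ extend to tame functionals on $\cP$. The same holds for $Q$.

Let $x\ne y$ in $\cC$. Both lie in one coset of a finitely generated subgroup of $N$, so $\epsilon_x-\epsilon_y$ is tame on $P$ and on $Q$. By Lemma~\ref{Lem:tame}, there is $f\in\cP+\cQ$ with $\ell_0(\rho f)=\epsilon_x(\rho)-\epsilon_y(\rho)$ for all $\rho\in P+Q$. Distinct algebra homomorphisms are linearly independent, so \eqref{eq:ev} gives
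\begin{equation}\label{eq:dipole}
\ell_0(f_x)=1,\qquad\ell_0(f_y)=-1,\qquad\ell_0(f_z)=0\quad(z\ne x,y).
\end{equation}

Let $L_1$ be the field generated by the ratios in (2). On $E_z$ write $\ell_0=\lambda_z\ell^z$, with $\lambda_z\in L^\times$ and $\ell^z$ taking values in $L_1$. Choose an $L_1$-linear map $\pi:L\to L_1$ with $\pi(\lambda_y)=1$. For $f'\in\cP_k+\cQ_k$, applying $\pi$ to $\ell_0(f')=0$ gives $\sum_z\pi(\lambda_z)\ell^z(f'_z)=0$. By Remark~\ref{Rem:fields} this extends to all $f'\in\cP+\cQ$. Taking $f'=f$ and using \eqref{eq:dipole}, we get $\lambda_x/\lambda_y=\pi(\lambda_x)\in L_1$. Since the $E_z$ span $M$, it follows that $L_1=L_0$.
\end{proof}

We now specialize to finite covers. Below, $N'$ ranges over the subgroups $N\cap V$, where $V$ is normal of $2$-power index in $G$.

\begin{lemma}\label{Lem:approx}
Fix finitely many $x\in\cC$ and finite-dimensional $E'_x\subseteq E_x$. For all sufficiently small $N'$, every functional on $\bigoplus E'_x$ extends to an $N'$-invariant functional on $\bigoplus_{x\in\cC}E_x$.
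\end{lemma}

\begin{proof}
We claim the groups $N'$ induce the full pro-$2$ topology on each finitely generated free factor $H$ of $N$. By Lemma~\ref{Lem:cert}, the torsion of $H_1(N';\F_2)$ has order at most two, so $t$ fixes it. Hence the subspaces $(t^{2^j}-1)H_1(N';\F_2)$ intersect in zero. For large $j$ such a subspace meets the finite subspace $H_1(H\cap N';\F_2)$ trivially. It is also $G$-invariant, as $t^{2^j}$ is central in $G/N'$. Let $N''\le N'$ be its preimage. Then $t$ acts on the $2$-group $N/N''$ with $2$-power order, so $N''$ belongs to our family. Moreover $H\cap N''$ is the mod $2$ commutator subgroup of $H\cap N'$. Iterating proves the claim.

Free factors of $H$ are closed in its pro-$2$ topology. So for small $N'$, the given cosets $x$ lie in distinct $N'$-orbits. By finite-dimensionality, it remains to show that each nonzero $f\in H^1(H_i;kH_i)$ is detected by a functional invariant under a normal subgroup $K\le H_i$ of $2$-power index.

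View $f$ as a nonconstant locally constant function on the ends of $H_i$. Choose $g\in H_i$, not a proper power, with $f(g^\infty)\ne f(g^{-\infty})$. The functional
\[
f'\longmapsto\sum_{h\in K\langle g\rangle/\langle g\rangle}\bigl(f'(hg^\infty)-f'(hg^{-\infty})\bigr)
\]
is well defined and $K$-invariant, because only finitely many cosets in $H_i/\langle g\rangle$ contribute for a given $f'$. The subgroup $\langle g\rangle$ is a centralizer, hence closed. So for small $K$ only the trivial coset contributes for $f$.
\end{proof}

\begin{proposition}\label{Prop:functional}
For every nonzero $v\in M$, there is a functional $\eta:M\to k$ with $\eta(v)\ne0$ which is invariant under a shallow subgroup.
\end{proposition}

\begin{proof}
We suppress $\ell_0$ when writing ratios. Choose nonzero $e_i\in E_{H_i}$. Let $A\subseteq L_0$ be the $k$-algebra generated by all $u/ge_i$, with $g\in N$ and $u\in E_{gH_i}$. By Proposition~\ref{Prop:birational}, its fraction field is $L_0$. Its $k$-points are the families of functionals on the $E_x$, each taken up to scale, which are nonzero on all $ge_i$. The groups $H_i$ and the modules $E_{H_i}$ are finitely generated, so $A$ is generated by the $N$-translates of a finite set $\Omega$.

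\smallskip
\emph{The variety.} Given $N'$, let $\fp$ be the radical of the ideal generated by all $a-ga$, with $a\in A$ and $g\in N'$. It is $N$-invariant, and $A/\fp$ is a finitely generated $k$-algebra. The points of $S=\operatorname{Spec}A/\fp$ are the $N'$-fixed families.

Such a family is determined by one $x$ from each of the finitely many $N'$-orbits. Let $y_1,\dots,y_q$ be a basis for the stabilizer of $x$ in $N'$. Over the stabilizer, $E_x$ has $q$ generators and the single relation $(y_1-1,\dots,y_q-1)$. So a nonzero functional fixed up to scale is given by a character $\chi\in(k^\times)^q$ and a vector $\zeta\in k^q-\{0\}$ with
\[
\sum_j\zeta_j(\chi_j-1)=0.
\]
These pairs form an open subset of an affine bundle over $k^q-\{0\}$. Thus $S$ is the image of an open subset of an irreducible variety.

Let $0\ne a\in A$. By Lemma~\ref{Lem:approx}, for small $N'$ neither the numerator of $a$ nor any $e_i$ vanishes identically on the space of $N'$-invariant functionals. By normality of $N'$, neither does any $ge_i$, and these fall into finitely many $N'$-orbits. So $a\notin\fp$. Therefore, for small $N'$, the ideal $\fp$ is prime and the local ring $\cO=A_\fp$ contains any prescribed finite subset of $L_0$.

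\smallskip
\emph{The birational map.} For each $a\in\Omega$, write $t^{-1}a=a'/a''$ with $a',a''\in A$. Let $\Omega'$ consist of the ratios $u/v$, for $u$ in a finite generating set of the $kN$-module $M$, and $gv/v$, for $g$ in a finite symmetric generating set of $G$. Fix $N'=N\cap V$ so that $\cO$ contains $\Omega'$, $t^{\pm1}\Omega$ and all $1/ta''$.

Since $\cO$ is $N$-invariant, $t^{\pm1}A\subseteq\cO$. Let $\theta:A\to k(S)$ send $a$ to the residue of $ta$. As $t$ normalizes $N'$, the map $\theta$ is $N'$-invariant, so $\ker\theta\supseteq\fp$. The field generated by its image is $N$-invariant and contains the residue $\theta(a')/\theta(a'')$ of each $a\in\Omega$. So this field is $k(S)$, and comparing dimensions gives $\ker\theta=\fp$.

Thus $t$ maps $\cO$ to itself by a local homomorphism. If $a\in A-\fp$, then $t^{-1}a\in\cO$ maps to a unit, so it is a unit. Hence $t\cO=\cO$, and $G/N'$ acts birationally on $S$.

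\smallskip
\emph{The periodic point.} Choose a dense open $Z\subseteq S$ on which $t$ is an open immersion and the finitely many residues of $N\Omega'$ are regular. Theorem~\ref{Thm:periodic} gives a periodic point with orbit in $Z$. The residues of all $G$-translates of $\Omega'$ are regular there. Evaluation gives a homomorphism to $k$ from the algebra these translates generate. It is invariant under $U=\langle N',t^n\rangle$ for some $n>0$.

This algebra contains $u/v$ for every $u\in M$. Let $\eta(u)$ be the value of $u/v$. Then $\eta(v)=1$, and the identity $gu/v=g(u/v)\cdot(gv/v)$ shows that
\[
\eta(gu)=\chi(g)\,\eta(u)\qquad(g\in U)
\]
for a character $\chi:U\to k^\times$. Its image is finite, as $U$ is finitely generated. Since $U\supseteq N'\supseteq V^{(1)}$, we have $\ker\chi\supseteq V^{(2)}$. So $\ker\chi$ is shallow.
\end{proof}

\begin{corollary}\label{Cor:M}
The space $M$ is one-dimensional.
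\end{corollary}

\begin{proof}
We know $M\ne0$. If $\dim M\ge2$, then two applications of Proposition~\ref{Prop:functional} give independent functionals $\eta_1,\eta_2$ invariant under a common shallow subgroup $U$. Put $K=U\cap N$. A class in $H_1(K;k)$ defines a functional on $\cA_k$ through the augmentation
\[
\cA_k/k=H^1(N;kN)=H^1(K;kK)\longrightarrow H^1(K;k).
\]
This map is $U$-equivariant, and it is onto because $K$ is free. So the functional determines the class. Every $K$-invariant functional on $\bigoplus E_x$ arises this way, since on each orbit it is given by a homology class of the stabilizer. Thus $\eta_1,\eta_2$ come from independent $U$-invariant classes in $H_1(K;k)$. These are torsion elements, contradicting Lemma~\ref{Lem:cert}.
\end{proof}

\section{Recognition by solvable quotients}\label{s:solv}

We need a theorem of Bowditch \cite{Bo04}: \emph{if $G$ is of type $FP_2$ over a field $k$ and $H^2(G;kG)$ has a one-dimensional invariant subspace, then $G$ is virtually a closed surface group.}

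\begin{proof}[Proof of Theorem~\ref{Thm:cup}]
Suppose first that $G$ is one-ended. The finite-index subgroup chosen in Section~\ref{s:pair} is a finitely generated mapping torus of a free group. So it is finitely presented, by Feighn and Handel \cite{FH}. By \eqref{eq:M}, Corollary~\ref{Cor:M} and Bowditch's theorem, $G$ is virtually a closed surface group. Being torsion-free, it is a closed surface group \cite[Chapter V]{DD}.

In general, if $G$ is not free, then $G=K*K'$ with $K$ one-ended. The preimage of a shallow subgroup of $K$ under the retraction $G\to K$ is shallow, and retracts onto that subgroup. So $K$ inherits the hypotheses and is a closed surface group. If $K'\ne1$, it maps onto $\Z/2$. Then $G$ has a subgroup $U$ of index two with $K*K$ as a free factor, and $\cupr(U)\ge2$. Hence $K'=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:fitting}]
The quotients of $\Gamma$ by the terms of its lower central series are torsion-free. The corresponding quotients of $G$ have the same profinite completions, so they are torsion-free too. Thus $G$ is residually torsion-free nilpotent, hence bi-orderable and residually-$2$. Let $G_0=G$ and $G_{i+1}=[G_i,G_i]G_i^2$. Since $G$ and $\Gamma$ have the same pro-$2$ completion, $H_1(G_i;\Z)$ has no $2$-torsion. So this chain makes $G$ admissible.

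Finite groups of Fitting length at most four are closed under subgroups, quotients and finite products. So $G$ and $\Gamma$ have isomorphic completions with respect to this class. Let $U\le G$ be shallow. The quotient of $G$ by the core of $U$ has Fitting length at most three. Hence every normal subgroup of $2$-power index in $U$ is open in the topology of that completion. The same holds for the corresponding finite-index subgroup $\Delta\le\Gamma$. So $U$ and $\Delta$ have the same pro-$2$ completion.

Inflation from the pro-$2$ completion is bijective on $H^1(\,\cdot\,;\F_2)$ and injective on $H^2(\,\cdot\,;\F_2)$. Thus $\cupr(U)=\cupr(\Delta)\le1$, and Theorem~\ref{Thm:cup} applies. Among free and closed surface groups, $\cupr(G)$ and $H_1(G;\Z)$ determine $G$. Therefore $G\cong\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:genus}]
By Theorem~\ref{Thm:JZ}, a group in the solvable genus is residually nilpotent. Apply Theorem~\ref{Thm:fitting}.
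\end{proof}

We end by showing that derived length cannot replace Fitting length. The example plants a deep commutator in a relator, as Baumslag \cite{Ba67} does in the metabelian case and Nichols \cite[Section~7]{Ni} does on a sutured handlebody.

\begin{example}\label{ex:derived}
Let $F=\langle x,y\rangle$ be free, let $n\ge1$, and take $1\ne g\in F^{(n)}$. For large $j$, the word $u=xg^j$ is not conjugate to $x$. It has the same abelianization as $x$, so it is not a proper power and, by Nielsen's theorem, not primitive. The double $G=F*_{u=u'}F'$ is then residually free \cite{Ba62} but not free \cite{Sh}. Its relator is primitive in every free nilpotent quotient of $F*F'$, so $G$ is parafree of rank three.

By \cite[Lemma~7.3]{Ni}, a representation of derived length less than $n$ kills the Fox derivatives of $g^j$. It therefore sees the Jacobian of the relation $x=x'$. Correspondingly, $G$ and $F_3$ have the same quotients of derived length at most $n$. By Theorem~\ref{Thm:fitting}, a finite quotient of Fitting length at most four tells them apart.
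\end{example}

\begin{thebibliography}{JZM}

\bibitem[Ba62]{Ba62} G. Baumslag, \emph{On generalised free products}, Math. Z. 78 (1962).

\bibitem[Ba67]{Ba67} G. Baumslag, \emph{Some groups that are just about free}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[BS]{BS} A. Borisov and M. Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. 160 (2005).

\bibitem[Bo02]{Bo02} B. H. Bowditch, \emph{Groups acting on Cantor sets and the end structure of graphs}, Pacific J. Math. 207 (2002).

\bibitem[Bo04]{Bo04} B. H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. 576 (2004).

\bibitem[Co]{Co} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge Univ. Press, 2006.

\bibitem[Di]{Di} W. Dicks, \emph{An improved proof of the Almost Stability Theorem}, arXiv:1811.00913.

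\bibitem[DD]{DD} W. Dicks and M. J. Dunwoody, \emph{Groups acting on graphs}, Cambridge Univ. Press, 1989.

\bibitem[FH]{FH} M. Feighn and M. Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999).

\bibitem[Fi]{Fi} S. P. Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, arXiv:2403.18758.

\bibitem[FLS]{FLS} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem[Hr]{Hr} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem[Hu]{Hu} I. Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. 23 (1970).

\bibitem[JZ21]{JZ21} A. Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. 27 (2021).

\bibitem[JZ23]{JZ23} A. Jaikin-Zapirain, \emph{The finite and solvable genus of finitely generated free and surface groups}, 2023.

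\bibitem[JZM]{JZM} A. Jaikin-Zapirain and I. Morales, \emph{Prosolvable rigidity of surface groups}, preprint.

\bibitem[Ki]{Ki} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem[KL]{KL} D. Kielak and M. Linton, \emph{Virtually free-by-cyclic groups}, arXiv:2302.11500.

\bibitem[Lo]{Lo} L. Lov\'asz, \emph{Flats in matroids and geometric graphs}, in Combinatorial Surveys, Academic Press, 1977.

\bibitem[Mo]{Mo} I. Morales, \emph{On the profinite rigidity of free and surface groups}, arXiv:2211.12390.

\bibitem[Ni]{Ni} M. Nichols, \emph{Taut sutured handlebodies as twisted homology products}, arXiv:1810.07353.

\bibitem[OS]{OS} B. Okun and K. Schreve, \emph{Orders and fibering}, arXiv:2403.16102.

\bibitem[Sh]{Sh} A. Shenitzer, \emph{Decomposition of a group with a single defining relation into a free product}, Proc. Amer. Math. Soc. 6 (1955).

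\bibitem[Va]{Va} Y. Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. 27 (2018).

\bibitem[Wi]{Wi} H. Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. 31 (2018).

\end{thebibliography}

\end{document}
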